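\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cm}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\sloppy
\title{Frame set for almost every rational function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0\le M\le N-2$. We show that for almost all complex polynomials $P,Q$ of degrees $M,N$ the Gabor system
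$$\G(g;\alpha,\beta)=\{e^{2\pi i\beta mt}g(t-\alpha n)\}_{m,n\in\Z},\qquad g=P/Q,$$
is a frame if and only if $\alpha\beta<1$. Neither positivity of the window nor irrationality of $\alpha\beta$ is assumed. There are versions for $M=N-1$, for prescribed poles and for real-valued windows. For irrational $\alpha\beta$ we give a necessary and sufficient condition which is valid for every rational window.
\end{abstract}

\maketitle

\section{Introduction}
Fix a window $g\in L^2(\R)$ and two positive numbers $\alpha,\beta$. The Gabor system $\G(g;\alpha,\beta)$ consists of the functions $g_{m,n}(t)=e^{2\pi i\beta mt}g(t-\alpha n)$, $m,n\in\Z$. It is called a frame if
$$A\|f\|_2^2\le\sum_{m,n\in\Z}|(f,g_{m,n})|^2\le B\|f\|_2^2,\qquad f\in L^2(\R),$$
with some $A,B>0$. The frame set problem asks for all pairs $(\alpha,\beta)$ for which this happens, see the survey \cite{Myst}. Such pairs satisfy $\alpha\beta\le1$, and the Balian--Low theorem excludes equality if $g$ or $\hat g$ is continuous and decays, say, exponentially \cite[Corollary 7.5.1, Section 8.4]{Gro}. The problem has been solved for few windows. They include totally positive functions \cite{GS,TP}, the characteristic function of an interval \cite{DS} and the first Hermite function \cite{FP}.

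This paper is about rational windows. Their systematic study was begun by Belov, Kulikov and Lyubarskii \cite{BKL}, who proved two main results about $g(t)=\sum_{k=1}^N a_k/(t-iw_k)$. If all $a_k$ and $w_k$ are positive, then every pair with $\alpha\beta\le 1$ gives a frame. If the numbers ${\rm Re}\,w_k$ are distinct and $\sum a_ke^{2\pi w_ky}\ne0$ for $y>0$, then every pair with irrational $\alpha\beta<1$ gives a frame. The first result concerns a null set of windows. The second one applies to almost every window, but leaves undecided a sequence of rational densities tending to $1$, see \cite[Remark 1.5]{BKL}. These densities do carry obstructions: for instance, a sufficiently regular odd window never gives a frame when $\alpha\beta=n/(n+1)$ \cite{LN}. More recent papers treat particular rational windows \cite{Gh1,Gh2} or irregular sets of time-frequency shifts \cite{BS,Sem}.

We prove that for almost every rational window there are no obstructions at all below the critical hyperbola. Here and below ``almost every'' refers to the Lebesgue measure on the coefficients, and the exceptional set of windows does not depend on $(\alpha,\beta)$.

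\begin{theorem}\label{main}
Let $0\le M<N$. For almost every pair of complex polynomials $P,Q$, where $\deg P\le M$ and $Q$ is monic of degree $N$, the system $\G(P/Q;\alpha,\beta)$ is a frame for all $\alpha,\beta>0$ with $\alpha\beta<1$. If $M\le N-2$, then no other pair $(\alpha,\beta)$ gives a frame.
\end{theorem}

Thus the largest possible frame set is typical among rational windows with any given rate of decay $|t|^{-k}$, $k\ge2$. When all numerators are allowed, the poles can be fixed in advance, and real-valued windows can be treated as well.

\begin{theorem}\label{poles}
Let $Q$ be a polynomial of degree $N\ge2$ without real zeros.
\begin{enumerate}
\item Suppose that $Q$ has a multiple zero or two zeros with different imaginary parts. Then for almost every complex polynomial $P$ with $\deg P<N$ the system $\G(P/Q;\alpha,\beta)$ is a frame for all pairs with $\alpha\beta<1$.
\item Suppose that $Q$ has real coefficients. Then for almost every real polynomial $P$ with $\deg P<N$ the system $\G(P/Q;\alpha,\beta)$ is a frame for all pairs with $\alpha\beta<1$, except for at most countably many pairs with $\alpha\beta\in\Q$.
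\end{enumerate}
\end{theorem}

At irrational densities no genericity is needed. Put $\hat g(y)=\int g(t)e^{-2\pi ity}\,dt$. For rational $g$ this function may have a jump at the origin, and $\hat g(y\pm0)$ denote its one-sided limits.

\begin{theorem}\label{irr}
Let $g\in L^2(\R)$ be a non-zero rational function and let $\alpha\beta<1$, $\alpha\beta\notin\Q$. The system $\G(g;\alpha,\beta)$ is not a frame if and only if there are $x\in\R$, a choice of the sign and a non-zero \emph{finitely supported} sequence $(c_m)$ such that
\begin{equation}\label{obst}
\sum_m c_m\,\hat g\left(x+n\beta-\frac m\alpha\pm0\right)=0\qquad\text{for all }n\in\Z.
\end{equation}
\end{theorem}

Relation \eqref{obst} is easy to rule out by looking at the exponential polynomial
\begin{equation}\label{jump}
\phi(y)=-\oint g(t)e^{-2\pi ity}\,dt,
\end{equation}
where the contour goes once counterclockwise around all the poles. We call it the \emph{jump function} of $g$.

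\begin{corollary}\label{cor}
In the setting of Theorem \ref{irr} the system is a frame unless $\phi$ has zeros $y\in(0,\beta]$ and $y'\in[-\beta,0)$ with $y-y'\in\beta\Z+\frac1\alpha\Z$. In particular, for every non-zero rational window the non-frame pairs with $\alpha\beta<1$ lie on countably many curves.
\end{corollary}

This removes the restrictions on the location and the multiplicity of the poles from \cite[Theorem 1.3]{BKL}, and it also allows $\phi$ to have positive zeros. Exceptional curves other than hyperbolas do occur. Take $g(t)=((1-2\pi it)^2+1)^{-1}$, so that $\hat g(y)=e^{-y}\sin y\,\chi_{(0,\infty)}(y)$. The function
$$\hat g(y)-2e^{-h}\cos h\,\hat g(y-h)+e^{-2h}\hat g(y-2h)$$
equals $e^{-y}\sin(h-|y-h|)$ on $[0,2h]$ and is zero elsewhere. For $\frac{3\pi}2\le h<2\pi$ it vanishes on $\pi+(2h-2\pi)\Z$. Hence none of the pairs $(\alpha,\beta)=(1/h,2h-2\pi)$ gives a frame, while $\alpha\beta$ runs through $[\frac23,1)$. Other rational windows which fail to give frames can be found in \cite{BKL}.

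\begin{remark}
At rational densities our results are metric. They do not tell whether a given window belongs to the exceptional null set. For $M=N-1$ the hyperbola $\alpha\beta=1$, which is not covered by Theorem \ref{main}, is governed by the classical Zak transform criterion \cite[Section 8.3]{Gro}.
\end{remark}

\subsection{Strategy of the proof}
From now on $h=1/\alpha$, so that $\alpha\beta<1$ means $\beta<h$. The Fourier transform maps $\G(g;\alpha,\beta)$ to $\G(\hat g;\beta,\alpha)$, up to unimodular factors. Hence the criterion of Ron and Shen (\cite{RS}, \cite[Proposition 6.3.4]{Gro}) takes the following form.

\begin{theorem}\label{RS}
Put $G(x)=\{\hat g(x+n\beta-mh)\}_{n,m\in\Z}$. Then $\G(g;\alpha,\beta)$ is a frame exactly when there are $A,B>0$ such that $A\|c\|_2\le\|G(x)c\|_2\le B\|c\|_2$ for all $c\in\ell^2(\Z)$ and almost all $x\in\R$.
\end{theorem}

For rational $g$ the function $\hat g$ is bounded and decays exponentially, so only the lower estimate is at stake.

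Our starting point is the method which Belov and Kulikov \cite{BK} developed for compactly supported windows and irrational densities, following \cite{BKL}. They discard rows of the Ron--Shen matrix until only finite blocks are left, and they show by analyticity that the determinant of one block is not identically zero. The irrational rotation then brings this block back with bounded gaps. They also use that a generic complex curve misses the origin. We apply these ideas as follows.

\begin{enumerate}
\item Although $\hat g$ is not compactly supported, $G(x)c$ is a sequence of values of an exponential spline. Thus finitely many rows involve only finitely many parameters.
\item For irrational $\alpha\beta$ we take a block with the smallest kernel and let the rotation bring it back. When $x$ crosses a knot only one row changes, and this row can be discarded. It follows that the kernel does not change either, which forces $c=0$. No determinant has to be computed.
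\item For rational $\alpha\beta$ we use a block whose determinant is a non-zero entire function of the window. Its vanishing amounts to two real conditions, and there are two real parameters: $x$ and the position on the hyperbola. So a typical window has only countably many degenerate configurations. Replacing $g(t)$ by $g(t-is)$ multiplies the corresponding solutions by a real exponential, and for all but countably many $s$ they become unbounded.
\end{enumerate}
The last step is what takes us past the rational densities, which the method of \cite{BK} does not reach (see \cite[Section 4]{BK}). In Theorem \ref{poles} the poles cannot be moved, and we use the projective dimension theorem instead.

\section{Structure of the Ron--Shen matrices for rational functions}\label{prep}
Let $g=P/Q$, where $Q(t)=\prod_{k=1}^N(t-\tau_k)$, $\deg P<N$ and $P\ne0$. We do not require $P$ and $Q$ to be coprime. Let $\E$ be the span of the functions $y^je^{-2\pi i\tau y}$, where $\tau$ is a zero of $Q$ and $j$ is less than its multiplicity. This space is translation invariant and has dimension $N$. By the partial fraction expansion, the map $P\mapsto\phi$ is a linear isomorphism from the polynomials of degree less than $N$ onto $\E$.

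A set $W$ of consecutive integers will be called a \emph{block}. A \emph{spline} on $W$ is a family of \emph{pieces} $F_m\in\E$, $m\in W$, such that
\begin{equation}\label{spline}
F_m-F_{m-1}=c_m\,\phi(\cdot-mh),\qquad m-1,\ m\in W,
\end{equation}
for some numbers $c_m$. If $W$ is finite, then the first piece and the numbers $c_m$ are coordinates on the space of splines, which thus has dimension $N+|W|-1$. All these definitions make sense even if some of the $\tau_k$ are real.

Suppose now that no $\tau_k$ is real. By the residue theorem $\hat g=\gamma_+$ on $(0,\infty)$ and $\hat g=\gamma_-$ on $(-\infty,0)$, where
$$\gamma_\pm(y)=\mp2\pi i\sum_{\pm\im\tau<0}\ \Res_{t=\tau}\,g(t)e^{-2\pi ity}.$$
The functions $\gamma_\pm$ belong to $\E$, they decay exponentially at $\pm\infty$, and $\gamma_+-\gamma_-=\phi$. Every bounded sequence $c$ therefore generates a spline on $\Z$, namely
\begin{equation}\label{gen}
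F_m=\sum_{k\le m}c_k\gamma_+(\cdot-kh)+\sum_{k>m}c_k\gamma_-(\cdot-kh).
\end{equation}
Let $G(x\pm)$ be the matrices with the entries $\hat g(x+n\beta-mh\pm0)$. Then
\begin{equation}\label{rows}
(G(x+)c)_n=F_m(x+n\beta)\quad\text{if}\quad mh\le x+n\beta<(m+1)h.
\end{equation}
In this situation we say that the \emph{sample} $n$ lies in the \emph{cell} $m$. The same formula holds for $G(x-)$ with the cells $(mh,(m+1)h]$. Since $\beta<h$, every cell has a sample in its interior.

\begin{lemma}\label{edge}
Let $\beta<h$ and let $c\ne0$ be a finitely supported sequence with $G(x+)c=0$ or $G(x-)c=0$. Then $\phi$ has zeros $y\in(0,\beta]$ and $y'\in[-\beta,0)$, both of which lie in $x+\beta\Z+h\Z$.
\end{lemma}
\begin{proof}
Let $m$ be the first index with $c_m\neq0$. All pieces $F_k$ with $k<m$ coincide, so $F_{m-1}(x+n\beta)=0$ for all sufficiently negative $n$. This sequence satisfies a linear recurrence with constant coefficients and non-zero characteristic roots. Hence it vanishes for all $n$. Choose $n$ with $y=x+n\beta-mh\in(0,\beta]$. This sample lies in the cell $m$, so $0=F_m(x+n\beta)=c_m\phi(y)$. The zero $y'$ is obtained in the same way from the last non-zero coefficient.
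\end{proof}

Corollary \ref{cor} follows from Theorem \ref{irr} and this lemma. The curves in its statement are the hyperbolas $\alpha\beta\in\Q$ and the curves $k\beta+l/\alpha=y-y'$, where $k,l\in\Z$ and $y'<0<y$ are zeros of $\phi$.

\section{Irrational densities}
In this section $\beta<h$ and $\beta/h\notin\Q$. We first show that, unless $x$ belongs to a finite set, one coefficient can be recovered from boundedly many rows.

\begin{lemma}\label{recover}
There are a finite set $E\subset[0,\beta]$ and an integer $K$ with the following property. For every $\delta>0$ there is $C_\delta$ such that
$$|c_0|\le C_\delta\sum_{|n|\le K}|(G(x+)c)_n|$$
for all $c\in\ell^2(\Z)$ and all $x\in[0,\beta)$ with $\dist(x,E)\ge\delta$.
\end{lemma}
\begin{proof}
In \eqref{rows} the number $x$ distributes the samples among the cells, and it also enters the arguments of the pieces. We use a real number $\omega$ for the first purpose and a complex variable $\zeta$ for the second.

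Let $\K$ be the field of meromorphic functions of $\zeta\in\Cm$. Consider splines over $\K$, that is, families satisfying \eqref{spline} with $F_m\in\K\otimes\E$ and $c_m\in\K$. Substituting $y=\zeta+n\beta$ into $F_m$ gives an element $F_m(\zeta+n\beta)$ of $\K$. For a non-empty finite block $W$ let $V_W(\omega)$ be the $\K$-linear space of the splines on $W$ such that
\begin{equation}\label{formal}
F_m(\zeta+n\beta)=0\quad\text{whenever } m\in W\text{ and } mh\le\omega+n\beta<(m+1)h.
\end{equation}
The set of pairs $(n,m)$ occurring here is a right-continuous step function of $\omega$ with a locally finite set of jumps, all of which lie in $\beta\Z+h\Z$.

If one piece of a solution is zero, then a neighbouring piece has the form $\pm c_k\phi(\cdot-kh)$. Any one equation in its cell gives $c_k\phi(\zeta+n\beta-kh)=0$, and so $c_k=0$. Thus restriction to a smaller block is injective. Note that this argument needs only one equation in each cell.

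\medskip
\emph{Step 1: all long blocks have the same dimension.} For integers $k,l$ the substitution $\zeta\mapsto\zeta-l\beta+kh$, $y\mapsto y+kh$ shows that
$$\dim V_{W+k}(\omega)=\dim V_W(\omega+l\beta-kh).$$
Let $r$ be the minimum of $\dim V_W(\omega)$ over all $W$ and $\omega$. By right continuity it is attained for some block $W_0$ and all $\omega$ in some interval $I$. Since $h/\beta$ is irrational, the integers $k$ with $\omega-kh\in I+\beta\Z$ have bounded gaps, uniformly in $\omega$. So there is $L$ such that, for every $\omega$, every block $W$ with $|W|\ge L$ contains a block $W_0+k$ with $\dim V_{W_0+k}(\omega)=r$. Call such $W$ long. By injectivity of the restriction and minimality of $r$, we have $\dim V_W(\omega)=r$ for all long $W$ and all $\omega$. In particular, restriction from a long block to a smaller long block is bijective.

\medskip
\emph{Step 2: for a long block $W$ the space $V_W(\omega)$ does not depend on $\omega$.} It suffices to compare $\omega_*=m_*h-n_*\beta$ with a slightly smaller $\omega$. Take a finite block $W'\supset W$ which contains $m_*-L-1,\dots,m_*$. By irrationality, $n_*$ is the only integer $n$ with $\omega_*+n\beta\in h\Z$. So the systems \eqref{formal} on $W'$ for $\omega$ and for $\omega_*$ differ in one equation only, which reads
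\begin{equation}\label{two}
F_{m_*-1}(\zeta+n_*\beta)=0\quad\text{for }\omega,\qquad F_{m_*}(\zeta+n_*\beta)=0\quad\text{for }\omega_*.
\end{equation}
Discard this equation, and let $V^\circ$ be the space of solutions of the remaining ones. As $\beta<h$, the cells $m_*-1$ and $m_*$ still contain the samples $n_*-1$ and $n_*+1$. Therefore restriction to the first $L$ cells of $W'$ is injective on $V^\circ$. No equation was removed from these cells, so $\dim V^\circ\le r$. But $V^\circ$ contains the $r$-dimensional spaces $V_{W'}(\omega)$ and $V_{W'}(\omega_*)$. Hence the three spaces coincide, and restriction to $W$ gives $V_W(\omega)=V_W(\omega_*)$.

\medskip
\emph{Step 3: conclusion.} We have also shown that the elements of $V_{W'}(\omega_*)$ satisfy both equations \eqref{two}. Their difference gives $c_{m_*}=0$. Take $W=\{-L,\dots,L\}$ and $m_*=n_*=0$. Then $c_0$ vanishes on $V_W(0)$, and so on $V_W(\omega)$ for every $\omega$. By linear algebra over $\K$, the functional $c_0$ is a linear combination of the functionals in \eqref{formal}:
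$$c_0=\sum_{(n,m)}\lambda_n(\zeta)F_m(\zeta+n\beta),\qquad\lambda_n\in\K,$$
for all splines on $W$. As $\omega$ runs over $[0,\beta)$ only finitely many systems occur, so finitely many functions $\lambda_n$ suffice. Let $E$ be the set of their poles in $[0,\beta]$. It remains to apply the identity to the spline \eqref{gen} with $\omega=\zeta=x$ and to use \eqref{rows}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irr}]
For finitely supported $c$ we have $G(x')c\to G(x\pm)c$ in $\ell^2(\Z)$ as $x'\to x\pm0$. So \eqref{obst} is incompatible with the lower estimate in Theorem \ref{RS}.

Conversely, assume that there is no relation \eqref{obst}. Take $E$ from Lemma \ref{recover}; we may assume that it is not empty. By irrationality only finitely many integers $k$ satisfy $kh\in E-E+\beta\Z$. Let $d$ be the largest of their absolute values.

There is $\kappa>0$ such that $\|G(x+)c\|_2\ge\kappa\|c\|_2$ for all $x$ and all $c$ whose support has diameter at most $d$. Indeed, after shifting rows and columns we may assume that $c$ is a unit vector supported in $[0,d]$ and that $x\in[0,\beta]$. If there were no such $\kappa$, then a limit along a sequence with monotone $x$ and convergent $c$ would give \eqref{obst}.

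The inner product of the columns $m$ and $k$ of $G(x+)$ is at most $Ce^{-\eta|m-k|}$ in absolute value, with $C,\eta>0$ independent of $x$. Choose $R>2d$ with $C\sum_{|j|>R}e^{-\eta|j|}\le\frac34\kappa^2$. Then choose $\delta>0$ such that
$$\dist(kh,E-E+\beta\Z)\ge2\delta,\qquad d<|k|\le R.$$

Fix $x$ and let $S=\{m:\dist(x-mh,E+\beta\Z)<\delta\}$. Any two elements of $S$ differ either by at most $d$ or by more than $R$. So $S$ splits into clusters of diameter at most $d$, with distances greater than $R$ between them. Write $c=c'+c''$, where $c'$ is supported in $S$ and $c''$ outside $S$. By the choice of $\kappa$ and $R$,
$$\|G(x+)c'\|_2^2\ge\kappa^2\|c'\|_2^2-\tfrac34\kappa^2\|c'\|_2^2=\tfrac14\kappa^2\|c'\|_2^2.$$
For $m\notin S$ define $n_m$ by $x+n_m\beta-mh\in[0,\beta)$. After a shift of rows and columns, Lemma \ref{recover} gives
$$|c_m|\le C_\delta\sum_{|n-n_m|\le K}|(G(x+)c)_n|.$$
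The integers $n_m$ are distinct because $\beta<h$. Hence $\|c''\|_2\le(2K+1)C_\delta\|G(x+)c\|_2$. Finally,
$$\tfrac12\kappa\|c'\|_2\le\|G(x+)c\|_2+\|G(x+)\|\,\|c''\|_2.$$
The last two inequalities give the lower estimate in Theorem \ref{RS}, uniformly in $x$.
\end{proof}

\section{Rational densities}\label{rat}
There are countably many rational densities, so we may treat them one at a time. Fix coprime integers $0<p<q$ and parametrize the hyperbola $\alpha\beta=p/q$ by
$$\beta=pu,\qquad h=qu,\qquad u>0.$$
Since $u\in\beta\Z+h\Z$, the matrix $G(x+u)$ is obtained from $G(x)$ by shifting rows and columns. For $0<x<u$ the sample $n$ lies in the cell $\mu(n)=\lfloor np/q\rfloor$. We will study the equations
\begin{equation}\label{eqs}
F_{\mu(n)}(x+n\beta)=0
\end{equation}
for all $x\in[0,u]$. The endpoints correspond to the matrices $G(0+)$ and $G(u-)$.

Let $\T$ be the unit circle. For $z\in\T$ let $\ell_z$ be the $p$-dimensional space of sequences with $c_{m+p}=zc_m$. For $c\in\ell_z$ the spline \eqref{gen} satisfies
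\begin{equation}\label{floq}
F_{m+p}(y+pqu)=zF_m(y),\qquad m\in\Z.
\end{equation}
Let $Z(u,x,z)$ be the $q\times p$ matrix of the map $\ell_z\ni c\mapsto(F_{\mu(n)}(x+n\beta))_{0\le n<q}$, in the coordinates $c_0,\dots,c_{p-1}$. This is a form of the Zibulski--Zeevi matrix \cite[Section 8.3]{Gro}. Its entries are given by geometrically convergent series. They are real-analytic in $(u,x,z)$, linear in $P$ and continuous jointly in all variables, including the non-real poles.

Fourier series turn $G(x)$, $0<x<u$, into the operator of multiplication by $Z(u,x,\cdot)$ from $L^2(\T,\Cm^p)$ to $L^2(\T,\Cm^q)$. So compactness and Theorem \ref{RS} give the following.

\begin{lemma}\label{ZZ}
If $Z(u,x,z)$ is injective for all $x\in[0,u]$ and $z\in\T$, then $\G(g;\alpha,\beta)$ is a frame.
\end{lemma}

To count parameters we use the theorem of \L ojasiewicz: a set defined by finitely many real-analytic equations and inequalities is a countable union of connected real-analytic submanifolds \cite[Section 2]{BM}. We call these submanifolds strata. Dimension below means Hausdorff dimension, so a complex analytic set of complex dimension $k$ has dimension $2k$.

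\begin{lemma}\label{count}
Let $Y$ be a real-analytic manifold and let $\mathcal Z\subset\R^D\times Y$ be defined by finitely many real-analytic equations and inequalities. Suppose that for every $y\in Y$ the set $\{w:(w,y)\in\mathcal Z\}$ has dimension at most $k$. Then for almost every $w\in\R^D$ the set $\{y:(w,y)\in\mathcal Z\}$ is empty if $k+\dim Y<D$, and at most countable if $k+\dim Y=D$.
\end{lemma}
\begin{proof}
Apply the constant rank theorem to the projection of a stratum to $Y$, at a point where its rank is maximal. It shows that the stratum has dimension at most $k+\dim Y$. Strata of dimension less than $D$ project to null sets in $\R^D$. For a stratum of dimension $D$, almost every $w$ is a regular value of the projection by Sard's theorem, and then the preimage of $w$ is discrete.
\end{proof}

Next we find a non-vanishing determinant. Let $\mathcal W=\Cm^{M+1}\times\Cm^N$ be the space of $w=(P,\tau_1,\dots,\tau_N)$, with real $\tau_k$ allowed, and let $D$ be its real dimension. By \eqref{jump} the jump function $\phi_w(y)$ is entire in $(w,y)$. The same is true of the jump functions of $t^j/Q(t)$, $0\le j<N$, which we take as a basis of $\E$.

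Fix an integer $L\geq 1$ with $Lq/p\ge L+N-1$. Let $A(w,u,x)$ be the matrix which maps the coordinates $(F_0,c_1,\dots,c_{L-1})$ of a spline on $\{0,\dots,L-1\}$ to the numbers $F_{\mu(n)}(x+n\beta)$, $0\le n<Lq/p$. It has $L+N-1$ columns and at least as many rows, and its entries are entire functions.

\begin{lemma}\label{det}
For every $u>0$ and $x\in[0,u]$ some minor of $A(w,u,x)$ of order $L+N-1$ is not identically zero as a function of $w$.
\end{lemma}
\begin{proof}
We show that the matrix is injective for $P=1$, $Q=t^N$. This is a case of the Schoenberg--Whitney theorem \cite{SW}, and we include the short proof. Here $\E$ consists of the polynomials of degree less than $N$, and $\phi$ is a non-zero multiple of $y^{N-1}$. If $N=1$, then the pieces are constants and the claim is clear.

Let $N\ge2$. An element of the kernel is a piecewise polynomial function $F\in C^{N-2}[0,Lh]$ with at least $L+N-1$ distinct zeros. We may assume that $F$ is real. If one piece is zero, then a neighbouring piece is a multiple of $(y-mh)^{N-1}$, where $mh$ is the common endpoint. It vanishes at an interior point of its cell, so it is zero too. Continuing, we get $F=0$.

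Suppose that no piece is zero, so that $F$ has finitely many zeros. Denote by $\nu(f)$ the number of connected components of the zero set of $f$. For $f\in C^1$ we have $\nu(f')\ge\nu(f)-1$, because the points of maximum of $|f|$ in different gaps between the zeros lie in different components of the zero set of $f'$. The function $F^{(N-2)}$ is continuous and is linear on each of $L$ intervals, so $\nu(F^{(N-2)})\le L$. Thus $\nu(F)\le L+N-2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map from the zeros of $Q$ to its coefficients sends null sets to null sets, so we may work in $\mathcal W$. For fixed $y>0$ the entire function $w\mapsto\phi_w(y)$ is non-zero at $P=1$, $Q=t^N$, so its zero set has dimension at most $D-2$. By Lemma \ref{count}, almost every $w$ has the following property:
\begin{enumerate}
\item[(a)] $\phi_w$ has no zeros in $(0,\infty)$.
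\end{enumerate}
By Corollary \ref{cor} this takes care of all irrational densities.

Now fix $p/q<1$. By Lemma \ref{det}, for fixed $(u,x)$ the set of $w$ such that $A(w,u,x)$ is not injective has dimension at most $D-2$. By Lemma \ref{count}, almost every $w$ also has the following property:
\begin{enumerate}
\item[(b)] $A(w,u,x)$ is injective for all but countably many pairs $(u,x)$ with $u>0$, $0\le x\le u$.
\end{enumerate}

Let $\Sigma(w)$ be the set of triples $(u,x,z)$ with $u>0$, $0\le x\le u$ and $z\in\Cm\setminus\{0\}$ for which some non-zero spline on $\Z$ satisfies \eqref{floq} and all the equations \eqref{eqs}. Here we do not require that $|z|=1$. We claim that $\Sigma(w)$ is at most countable if $w$ satisfies (a) and (b).

Suppose that a spline satisfies \eqref{eqs} and that $F_{m-1}=0$. Then $F_m=c_m\phi_w(\cdot-mh)$ vanishes at a point of $(mh,(m+1)h)$, so $F_m=0$ by (a). Thus $F_0=0$ implies that $F_m=0$ for all $m\ge0$. In view of \eqref{floq}, a spline from the definition of $\Sigma(w)$ has $F_0\ne0$. It gives a non-zero element of the kernel of $A(w,u,x)$, so by (b) only countably many pairs $(u,x)$ occur. For a fixed pair, splines with distinct multipliers $z$ are linearly independent on $m\ge0$, being eigenvectors of the shift in \eqref{floq}. By the implication just proved, their pieces $F_0$ are linearly independent too. So there are at most $N$ multipliers, and the claim follows.

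For $s\in\R$ put
$$w^s=(P(\cdot-is),\tau_1+is,\dots,\tau_N+is),$$
which corresponds to the function $g(t-is)$. By \eqref{jump} we have $\phi_{w^s}(y)=e^{2\pi sy}\phi_w(y)$. Hence, if $(F_m)$ is a spline for $w^s$, then $(e^{-2\pi sy}F_m)$ is a spline for $w$ with the same zeros. Therefore
\begin{equation}\label{tilt}
(u,x,z)\in\Sigma(w^s)\quad\Longrightarrow\quad(u,x,ze^{-2\pi spqu})\in\Sigma(w).
\end{equation}

Let $\mathcal B$ be the set of $w$ with $P\ne0$ and non-real $\tau_k$ for which $Z(u,x,z)$ is not injective for some $u>0$, $x\in[0,u]$, $z\in\T$. This set is $\sigma$-compact, hence measurable. If $w^s\in\mathcal B$, then $\Sigma(w^s)$ contains a triple with $|z|=1$. By \eqref{tilt},
$$s=-\frac{\log|z'|}{2\pi pqu}\qquad\text{for some }(u,x,z')\in\Sigma(w).$$
So for almost every $w$ only countably many $s$ satisfy $w^s\in\mathcal B$. By Fubini's theorem there is $s$ for which $\{w:w^s\in\mathcal B\}$ is a null set. The map $w\mapsto w^s$ is an affine bijection, so $\mathcal B$ is a null set. Together with Lemma \ref{ZZ} this proves the first assertion.

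If $M\le N-2$, then $g\in L^1(\R)$. So $\hat g$ is continuous and decays exponentially, and the pairs with $\alpha\beta\ge1$ are excluded by the theorems quoted at the beginning of the introduction.
\end{proof}

\section{Prescribed poles and real-valued windows}
In this section $Q$ is fixed, and we parametrize the windows by their jump functions $\phi\in\E$. In both parts of Theorem \ref{poles} the polynomial $Q$ has a quadratic factor whose zeros either coincide or have different imaginary parts. Let $\E_0\subset\E$ be the corresponding two-dimensional subspace. A non-zero element of $\E_0$ has at most one real zero.

We keep the notation of Section \ref{rat}. For fixed $u$ the series \eqref{gen} converge for $c\in\ell_z$ whenever $z$ lies in a thin annulus $\mathcal A_u$ around $\T$. The matrix $Z(u,x,z)$ is then holomorphic in $(\phi,x,z)\in\E\times\Cm\times\mathcal A_u$. Since the maps $\phi\mapsto\gamma_\pm$ commute with translations, it depends on $\phi$ and $x$ only through $\phi(\cdot+x)$. Thus it fails to be injective exactly when
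\begin{equation}\label{cone}
\phi(\cdot+x)\in\mathcal C(u,z),
\end{equation}
where $\mathcal C(u,z)\subset\E$ is the algebraic cone defined by the vanishing of the maximal minors of $Z(u,0,z)$. The next lemma rests on the simple behaviour of windows with two poles, which were also considered in \cite{BKL}.

\begin{lemma}\label{pencil}
For all $u>0$ and $z\in\mathcal A_u$ the cone $\mathcal C(u,z)$ has complex dimension at most $N-2$.
\end{lemma}
\begin{proof}
A projective variety of codimension at most one meets every line \cite[Theorem I.7.2]{Har}. So it suffices to show that $\mathcal C(u,z)\cap\E_0=\{0\}$.

Suppose that $\phi\ne0$ lies in this intersection. Then there is a non-zero spline with pieces in $\E_0$ which satisfies \eqref{floq} and \eqref{eqs} with $x=0$. Since $q>p$, some cell contains two samples. The piece in this cell is zero, and so are the pieces in all its translates by $p\Z$. Let $F_k,\dots,F_l$ be a maximal run of non-zero pieces. Then $F_k$ is a multiple of $\phi(\cdot-kh)$, so a sample in the cell $k$ gives a zero of $\phi$ in $[0,h)$. Similarly, $F_l$ is a multiple of $\phi(\cdot-(l+1)h)$, so a sample in the cell $l$ gives a zero in $[-h,0)$. This is impossible for a non-zero element of $\E_0$.
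\end{proof}

\begin{proof}[Proof of Theorem \ref{poles}]
(1) For fixed $y>0$ the equation $\phi(y)=0$ defines a subspace of $\E$ of real codimension $2$. By Lemma \ref{count} almost every $\phi$ has no positive zeros, and Corollary \ref{cor} covers the irrational densities. For a rational density and fixed $(u,x,z)$, the set of $\phi$ satisfying \eqref{cone} has dimension at most $2N-4$ by Lemma \ref{pencil}. There are three real parameters: $u>0$, $x\in[0,u]$ and $z\in\T$. So almost every $\phi$ satisfies \eqref{cone} for none of their values, and Lemma \ref{ZZ} applies.

\medskip
(2) The real polynomials $P$ correspond to a real subspace $\E_\R$ with $\E=\E_\R\oplus i\E_\R$. If $\tau$ is a zero of $Q$, then $\E_\R$ contains the functions
$$-2\pi i\left(be^{-2\pi i\tau y}+\bar be^{-2\pi i\bar\tau y}\right),\qquad b\in\Cm.$$
For $y>0$ the two exponentials have different moduli, so these functions take all complex values at $y$. Hence the equation $\phi(y)=0$ again has real codimension $2$, and the irrational densities are handled as in (1).

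Fix a rational density. For real $g$ we have $\hat g(-y)=\overline{\hat g(y)}$. So, if $z\in\T$ and $G(x\pm)$ annihilates $c\in\ell_z$, then $G((-x)\mp)$ annihilates the sequence $(\overline{c_{-m}})\in\ell_z$. After a shift by $u$ we obtain
\begin{equation}\label{sym}
\phi(\cdot+x)\in\mathcal C(u,z)\quad\Longrightarrow\quad\phi(\cdot+u-x)\in\mathcal C(u,z)
\end{equation}
for $\phi\in\E_\R$, $x\in[0,u]$ and $z\in\T$.

Call a pair $(\phi,u)$ bad if \eqref{cone} holds for some $x\in[0,u]$ and $z\in\T$. We claim that for fixed $u$ the bad $\phi$ form a null set in $\E_\R$. Suppose not, and consider the strata of the set of triples $(\phi,x,z)$ satisfying \eqref{cone}. By Sard's theorem, the projection of some stratum to $\E_\R$ is a submersion at some point. So on an open subset of $\E_\R$ there are real-analytic functions $x(\phi)\in[0,u]$ and $z(\phi)\in\T$ for which both inclusions in \eqref{sym} hold. These functions extend holomorphically to a ball in $\E$ centred at a point of $\E_\R$. The inclusions are given by holomorphic equations, so they hold in this ball.

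Consider the holomorphic map $\Psi(\phi)=\phi(\cdot+x(\phi))$ on the ball. Its image lies in $\bigcup_{z\in\mathcal A_u}\mathcal C(u,z)$, which is a null set in $\E$ by Lemmas \ref{pencil} and \ref{count}. Hence its Jacobian vanishes identically. The differential of $\Psi$ at $\phi$ is the map $v\mapsto v+dx(v)\phi'$ followed by a translation, which is invertible. The determinant of the first map is $1+dx(\phi')$. Therefore $dx(\phi')=-1$. The same argument applied to the function $u-x(\phi)$ gives $dx(\phi')=1$. This contradiction proves the claim.

The set of bad pairs is $\sigma$-compact. By Fubini's theorem, for almost every $\phi\in\E_\R$ the bad values of $u$ form a null set. For fixed $\phi$ this set is the projection of the set of $(u,x,z)$ satisfying \eqref{cone}. Projecting the strata, we see that it is a countable union of connected subsets of $\R$. So it is at most countable, and Lemma \ref{ZZ} finishes the proof.
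\end{proof}

\end{document}
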